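\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\ve}{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Triple points in competition--diffusion systems]{On triple points and free boundary regularity for asymmetric competition--diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under strong competition, the solutions of a Lotka--Volterra system split into phases with disjoint supports. The general regularity theory for the resulting free boundary rests on monotonicity formulas which need symmetric competition rates and equal diffusion rates. We prove a regularity theorem without either assumption. For any number of species and in any dimension, the free boundary is a $C^{1,\alpha}$ hypersurface separating exactly two species, outside a closed set that carries none of the competition. For stationary states in the plane this set is discrete. The main argument adapts the blowup proof, due to Tolsa and Volberg, of Tsirelson's theorem on triple points.
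\end{abstract}

\maketitle

\section{Introduction}

Consider $m\geq2$ non-negative densities which solve, in an open set $\Omega\subset\R^n\times\R$, the Lotka--Volterra system
\begin{equation}\label{LV}
\partial_tu_i-d_i\Delta u_i=f_i-\beta\,u_i\sum_{j\neq i}a_{ij}u_j,\qquad i=1,\dots,m.
\end{equation}
Here $d_i>0$ and $a_{ij}>0$ are constants, and $|f_i|\leq Ku_i$. As $\beta\to\infty$, uniformly bounded solutions converge along a subsequence and the competition terms converge to measures $\mu_i$. The limit satisfies
\begin{gather}
u_i\geq0,\qquad u_iu_j=0\ \ (i\neq j),\qquad |f_i|\leq Ku_i,\label{S1}\\
d_i\Delta u_i-\partial_tu_i+f_i=\mu_i,\qquad 0\leq\mu_i\leq\sum_{j\neq i}\frac{a_{ij}}{a_{ji}}\,\mu_j.\label{S2}
\end{gather}
Let $\cS_K(\Omega)$ be the class of locally bounded $u=(u_1,\dots,u_m)$ for which \eqref{S1} and \eqref{S2} hold with some functions $f_i$ and Radon measures $\mu_i$. This is the parabolic form of the class of Conti, Terracini and Verzini \cite{CTV2}. We call $\mu=\sum_i\mu_i$ the {\em flux measure} of $u$. We say that $u$ is {\em stationary} if $u$ and the $f_i$ do not depend on $t$.

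We will see that every $u\in\cS_K(\Omega)$ is continuous. Its {\em free boundary} is $\Gamma=\Omega\cap\partial\{u\neq0\}$, and $\supp\mu\subset\Gamma$. Put
$$w_{ij}=\frac{d_i}{a_{ij}}\,u_i-\frac{d_j}{a_{ji}}\,u_j .$$
A point $X\in\Gamma$ is {\em regular} if, near $X$, all components but two, $u_i$ and $u_j$, vanish identically, and $w_{ij}$ is of class $C^{1,1/2}$ with spatial gradient $\nabla w_{ij}(X)\neq0$. The remaining points of $\Gamma$ form the {\em singular set} $\Sigma$, which is closed in $\Omega$. In the symmetric case the following is known.

\begin{theorem}\label{teosym}\cite{CTV1,CKL,TT}
Let $u\not\equiv0$ be stationary in a connected open subset of $\R^n$, with $K=0$ and $a_{ij}=a_{ji}$. Then $u$ vanishes to finite order at every point and $\dim_{\HH}\Sigma\leq n-2$. If $n=2$, then $\Sigma$ is locally finite and each of its points is the endpoint of finitely many regular arcs.
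\end{theorem}

Parabolic versions, for $a_{ij}=a_{ji}$ and equal $d_i$, are due to Caffarelli, Karakhanyan and Lin \cite{CKL} and to Dancer, Wang and Zhang \cite{DWZ}. The higher-dimensional theory depends on a frequency monotonicity formula. No such formula is known once either symmetry is broken.

The asymmetric problem has so far been understood in special situations. Terracini, Verzini and Zilio \cite{TVZ} treated stationary states in simply connected planar domains, under structural assumptions on the boundary data. They found that the interfaces may spiral around the singular points. Rotating spirals in the plane are constructed in \cite{STVZ}, and one-dimensional and radial states are studied in \cite{LT}. For two species with $d_1\neq d_2$ the limit is a Stefan problem without latent heat \cite{DHMP}. There Kriventsov and Soria-Carro \cite{KS} proved that flat interfaces are smooth; see also \cite{To}. For three or more species we know of no general regularity theorem with asymmetric rates in dimension $n\geq3$, or with unequal diffusion rates in the evolution problem. Our main result covers all these cases.

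\begin{theorem}\label{teo}
Let $n\geq1$ and $m\geq2$, let $d_i>0$ and $a_{ij}>0$ be arbitrary, and let $u\in\cS_K(\Omega)$. Then $u$ is continuous and the following hold.
\begin{itemize}
\item[(a)] $\mu(\Sigma)=0$.
\item[(b)] Near a regular point, $\Gamma$ is a graph of class $C^{1,\alpha}$ for every $\alpha<1$. If $i,j$ are the two species present there, then on $\Gamma$
$$\frac{d_i}{a_{ij}}\,|\nabla u_i|=\frac{d_j}{a_{ji}}\,|\nabla u_j|>0,\qquad d\mu_i=d_i\,|\nabla u_i|\,d\HH^{n-1}dt.$$
\item[(c)] For $\HH_p^{n+1}$-a.e.\ $X\in\Sigma$ we have $\sup_{Q_r(X)}|u|=o(r)$ as $r\to0$.
\end{itemize}
\end{theorem}

The H\"older classes, the balls $Q_r(X)$ and the Hausdorff measure $\HH^{n+1}_p$ are the parabolic ones. By (a) and (b), the limit of the competition terms in \eqref{LV} is exactly the classical flux through two-species interfaces. Points where three species meet contribute nothing. For stationary states we can say more.

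\begin{theorem}\label{teostat}
Let $u\not\equiv0$ be a stationary element of $\cS_K$ in a connected open set $D\subset\R^n$, $n\geq2$, with arbitrary $d_i>0$ and $a_{ij}>0$.
\begin{itemize}
\item[(a)] The regular set is open and dense in $\Gamma$, has full flux measure, and is real analytic if $K=0$. At every $x\in\Sigma$ we have $\sup_{B(x,r)}|u|=O(r^\gamma)$ for all $\gamma<4/3$.
\item[(b)] If $n=2$, then locally $u_i=\phi_i\cdot(v_i\circ F)$, where the $\phi_i$ are positive and continuous, $F$ is quasiconformal, and $v$ is a symmetric state as in Theorem \ref{teosym}. In particular, $u$ vanishes to finite order at every point, $\Sigma$ is locally finite, and each singular point is the endpoint of finitely many regular arcs.
\end{itemize}
\end{theorem}

Part (b) needs no assumption on the domain or on boundary values, and it allows reaction terms. Outside this planar stationary case we do not bound the Hausdorff dimension of $\Sigma$, and we make no claim about unique continuation.

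Theorem \ref{teo} is related to Tsirelson's theorem \cite{Ts}, which says that the harmonic measures of three disjoint domains have no common part. Our proof is built on the analytic proof of that theorem by Tolsa and Volberg \cite{TV}. Their argument was carried over to caloric measure, with a single heat operator, by Mourgoglou and Puliatti \cite{MP}. We also borrow from two other works. The removal of extra species near a flat interface is a variant of the clean-up lemma of \cite{CKL}. Regularity almost everywhere with respect to a flux measure was obtained through blowups by Andersson and Mikayelyan \cite{AM}, for a two-phase elliptic equation.

\section{Preliminary discussion}

Points of $\R^n\times\R$ are written $X=(x,t)$ and $Y=(y,s)$, and $\|X\|=\max(|x|,|t|^{1/2})$. The open balls of this metric are the cylinders $Q_r(X)$, and $Q_r=Q_r(0)$. They satisfy the Besicovitch covering theorem \cite{It}, so the differentiation theorems for Radon measures apply to them. A function $w$ is $C^{1,\alpha}$ if, locally, $\nabla w$ is $\alpha$-H\"older for this metric and
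$$|w(Y)-w(X)-\nabla w(X)\cdot(y-x)|\leq C\|Y-X\|^{1+\alpha}.$$
Implicit constants depend only on $n$, $m$, the $d_i$ and the $a_{ij}$, unless we indicate otherwise. We set $|u|=\sum_iu_i$ and $[g]_Q=(\fint_Q|g|^2)^{1/2}$. An {\em affine} function is always a function of $x$ alone, and for such $\ell$ we put
$$\|\ell\|_{X,r}=|\ell(x)|+r|\nabla\ell|,\qquad \|\ell\|=\|\ell\|_{0,1}.$$

Let $T_{X,r}(Y)=((y-x)/r,(s-t)/r^2)$. If $u\in\cS_K$ and $A>0$, then $A^{-1}u\circ T_{X,r}^{-1}$ belongs to $\cS_{Kr^2}$, with measures $(Ar^n)^{-1}T_{X,r}\#\mu_i$. Each $u_i$ is a non-negative subsolution of $\partial_t-d_i\Delta-K$. The mean value inequality, Caccioppoli's inequality, and \eqref{S2} tested with a bump function therefore give
\begin{equation}\label{basic}
\sup_{Q_r(X)}u_i+r\,[\nabla u_i]_{Q_r(X)}+\frac{\mu_i(Q_r(X))}{r^n}\lesssim\fint_{Q_{2r}(X)}u_i
\end{equation}
whenever $Q_{2r}(X)\subset\Omega$ and $Kr^2\leq1$.

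Two phases can be glued whenever their measures are proportional. Fix $i\neq j$ and put
$$b(\tau)=c_+\tau^+-c_-\tau^-,\qquad c_+=1/d_i,\quad c_-=1/d_j.$$
For $p,q>0$, the function $w=p\,d_iu_i-q\,d_ju_j$ satisfies $b(w)=pu_i-qu_j$. So in any open set where $p\mu_i=q\mu_j$ it solves
\begin{equation}\label{E}
\partial_tb(w)=\Delta w+g,
\end{equation}
with $g=pf_i-qf_j$ and $|g|\lesssim K|w|$. If the other components vanish in an open set, then so do their measures, and \eqref{S2} forces $\mu_i/a_{ij}=\mu_j/a_{ji}$. Thus $w_{ij}$ solves \eqref{E} there. Similarly, $\mu=0$ in any open set where at most one component is present.

In \cite{TV} the measures are made proportional by blowing up at a Lebesgue point of their densities, along doubling scales. Sobolev compactness gives strong $L^2$ convergence of the rescaled functions, with no need for a modulus of continuity. Two of the limiting phases then glue to a harmonic function, and unique continuation leaves no room for a third.

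The first steps of this argument do not see the values of $d_i$ and $a_{ij}$, which is why it suits our problem. The last step is not available. When $d_i\neq d_j$ the glued function only solves \eqref{E}, and we know of no unique continuation theorem for that equation. We show instead that a solution of \eqref{E} with non-zero flux has at least one zero with non-vanishing gradient (Lemma \ref{lemflat}). One such point suffices, because the limiting measures are proportional in the whole space. Finally, this point is stable under $L^2$ perturbations, even when further species are allowed (Lemma \ref{lemclean}).

\section{Proof of the theorems}

\subsection{Preliminary lemmas for two species}

A solution of \eqref{E} means a distributional solution with $w,\nabla w,g\in L^2_{loc}$. We set $b'(0)=c_+$.

\begin{lemma}\label{lemH2}
If $w$ solves \eqref{E} in $Q_1$, then $\partial_tw$ and $\nabla^2w$ are in $L^2_{loc}$, and $b'(w)\partial_tw=\Delta w+g$ a.e. For every affine $\ell$,
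$$[\nabla(w-\ell)]_{Q_{1/2}}+[\partial_tw]_{Q_{1/2}}\lesssim[w-\ell]_{Q_1}+[g]_{Q_1}.$$
\end{lemma}

\begin{proof}
Let $z=w-\ell$ and $z_h(x,t)=h^{-1}\int_t^{t+h}z(x,s)\,ds$, and define $g_h$ in the same way. Then
$$h^{-1}\bigl(b(w(x,t+h))-b(w(x,t))\bigr)=\Delta z_h+g_h.$$
Test this with $\vphi^2\partial_tz_h$, where $\vphi\in C_c^\infty(Q_1)$. Since $b'\geq\min c_\pm$, we get
$$\min c_\pm\int\vphi^2|\partial_tz_h|^2\leq\int\vphi\,\partial_t\vphi\,|\nabla z_h|^2-2\int\vphi\,\partial_tz_h\nabla\vphi\cdot\nabla z_h+\int\vphi^2g_h\,\partial_tz_h.$$
Using Young's inequality and letting $h\to0$,
$$\|\vphi\,\partial_tw\|_2\lesssim_\vphi\|\nabla z\|_{L^2(\supp\vphi)}+\|g\|_{L^2(\supp\vphi)}.$$
Hence $\partial_tb(w)=b'(w)\partial_tw$, and $\Delta w$ and $\nabla^2w$ are in $L^2_{loc}$.

Next, $\Psi=\int_\ell^wb'(\tau)(\tau-\ell)\,d\tau$ satisfies $0\leq\Psi\lesssim z^2$. As $\ell$ does not depend on $t$, we have $\partial_t\Psi=z\,\partial_tb(w)$. Testing \eqref{E} with $\vphi^2z$ gives
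$$\int\vphi^2|\nabla z|^2=2\int\vphi\,\partial_t\vphi\,\Psi-2\int\vphi z\,\nabla\vphi\cdot\nabla z+\int\vphi^2gz.$$
This bounds $\nabla z$ in $Q_{3/4}$, and the previous estimate then bounds $\partial_tw$ in $Q_{1/2}$.
\end{proof}

\begin{lemma}\label{lemstep}
For each $\alpha\in(0,1)$ there are $\kappa\in(0,1/4)$ and $\ve_1>0$ with the following property. Let $w$ solve \eqref{E} in $Q_1$, let $\ell$ be affine, and suppose that
$$0<e\leq\ve_1\|\ell\|,\qquad[w-\ell]_{Q_1}\leq e,\qquad[g]_{Q_1}\leq\ve_1e.$$
Then there is an affine $\ell'$ with $[w-\ell']_{Q_\kappa}\leq\kappa^{1+\alpha}e$ and $\|\ell'-\ell\|\lesssim e$.
\end{lemma}

\begin{proof}
We begin with a linear estimate. Let $z\in W^{1,2}(Q_{1/2})$ solve $c\,\partial_tz=\Delta z$, where $c=c(x_n)$ takes values in $\{c_+,c_-\}$, and assume $[z]_{Q_{1/2}}\lesssim1$. The equation is invariant under translations in $t$ and in $x'=(x_1,\dots,x_{n-1})$. So the energy inequalities give interior $L^2$ bounds for all the functions $\partial_t^k\nabla_{x'}^jz$ and their spatial gradients. By the Sobolev embedding, applied in $(x',t)$ and in $x_n$ separately, these functions are locally bounded. The equation then bounds $\partial_n^2z$ and $\partial_n^2\nabla_{x'}z$, and hence also $\partial_n\nabla_{x'}z$. Thus $z$, $\partial_tz$ and $\nabla^2z$ are bounded in $Q_{1/4}$, and there is an affine $\lambda$ with
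\begin{equation}\label{lin}
\|\lambda\|\leq C_0,\qquad|z-\lambda|\leq C_0\rho^2\quad\text{in $Q_\rho$, for $\rho\leq1/4$.}
\end{equation}
Fix $\kappa<1/4$ with $C_0\kappa^2\leq\kappa^{1+\alpha}/2$.

Suppose that the lemma fails for $w_k,g_k,\ell_k,e_k$, with $\ve_1=1/k$. By homogeneity we may assume $\|\ell_k\|=1$, so that $e_k\to0$ and, along a subsequence, $\ell_k\to\ell_\infty\not\equiv0$. By Lemma \ref{lemH2} and the Rellich--Kondrachov theorem, a further subsequence of $z_k=(w_k-\ell_k)/e_k$ converges to some $z$, weakly in $W^{1,2}(Q_{1/2})$ and strongly in $L^2(Q_{1/2})$. We may also assume $w_k\to\ell_\infty$ a.e. Since $\ell_\infty\neq0$ a.e., it follows that $b'(w_k)\to b'(\ell_\infty)$ a.e. Passing to the limit in
$$b'(w_k)\,\partial_tz_k=\Delta z_k+g_k/e_k$$
we obtain $b'(\ell_\infty)\partial_tz=\Delta z$. After a rotation \eqref{lin} applies, and $\ell'=\ell_k+e_k\lambda$ satisfies the conclusion for large $k$. This is a contradiction.
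\end{proof}

The next lemma is a form of the $C^{1,\alpha}$ theorem of \cite{KS}. We need it with $L^2$ hypotheses and a right-hand side.

\begin{lemma}\label{lemC1}
For each $\alpha\in(0,1)$ there is $\ve_2>0$ with the following property. Let $w$ solve \eqref{E} in $Q_2$, let $\|\ell\|=1$, and suppose that
$$[w-\ell]_{Q_2}+\|g\|_{L^\infty(Q_2)}\leq\ve\leq\ve_2.$$
Then in $Q_1$ the function $w$ is $C^{1,\alpha}$ and satisfies
$$|w-\ell|+|\nabla w-\nabla\ell|\lesssim_\alpha\ve,\qquad|w|+|\nabla w|>0.$$
\end{lemma}

\begin{proof}
Fix $X\in Q_1$ and note that $\|\ell\|_{X,1}\geq1/2$. Let $r_j=\kappa^j$ and $e_j=A\ve r_j^{1+\alpha}$, where the constant $A\geq1/\ve_1$ is so large that $[w-\ell]_{Q_1(X)}\leq e_0$. Starting from $\ell_0=\ell$, we construct affine functions with
$$[w-\ell_j]_{Q_{r_j}(X)}\leq e_j,\qquad\|\ell_j-\ell_{j-1}\|_{X,r_{j-1}}\lesssim e_{j-1}.$$
If these bounds hold up to step $j$, then $\|\ell_j-\ell\|_{X,1}\lesssim_\alpha\ve$. For $\ve_2$ small this gives $\|\ell_j\|_{X,r_j}\geq r_j/4\geq e_j/\ve_1$. Also $r_j^2\|g\|_\infty\leq\ve_1e_j$. So Lemma \ref{lemstep}, rescaled to $Q_{r_j}(X)$, provides $\ell_{j+1}$.

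The $\ell_j$ converge to an affine $\ell_X$ with
$$\|\ell_X-\ell\|_{X,1}\lesssim_\alpha\ve,\qquad[w-\ell_X]_{Q_r(X)}\lesssim_\alpha\ve r^{1+\alpha}\quad(0<r\leq1).$$
The conclusions follow from Campanato's characterization of H\"older spaces.
\end{proof}

The following lemma is our substitute for unique continuation.

\begin{lemma}\label{lemflat}
Let $W$ be a continuous solution of \eqref{E} in $\R^{n+1}$ with $g=0$. Suppose that $\omega=\Delta W^+-c_+\partial_tW^+$ is a non-zero positive measure. Then there is $X_1\in\supp\omega$ such that $W$ is $C^{1,1/2}$ near $X_1$, $W(X_1)=0$, and $\nabla W(X_1)\neq0$.
\end{lemma}

\begin{proof}
Clearly $\supp\omega\subset\{W=0\}$. Take a compact set $E\subset\supp\omega$ with $\omega(E)>0$. By Lemma \ref{lemH2}, $\Phi=|\nabla^2W|+|\partial_tW|$ is in $L^2_{loc}$. The derivatives of a Sobolev function vanish a.e.\ on its zero set. Applying this to $W$ and then to $\nabla W$, we see that $\Phi=0$ a.e.\ in $E$.

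We claim that for every $\Lambda>0$ there are $X_1\in E$ and $\rho>0$ with
\begin{equation}\label{big}
[W]_{Q_{2\rho}(X_1)}>\Lambda\rho^2\,[\Phi]_{Q_{2\rho}(X_1)}.
\end{equation}
Otherwise, testing $\omega$ with a bump function gives, for all $X\in E$ and $\rho>0$,
$$\omega(Q_\rho(X))\lesssim\rho^n[W]_{Q_{2\rho}(X)}\lesssim\Lambda\,|Q_{2\rho}|^{1/2}\,\|\Phi\|_{L^2(Q_{2\rho}(X))}.$$
Cover $E$ by cylinders $Q_\rho(X)$, $X\in E$, whose doubles have bounded overlap. Let $E_\rho$ be the $2\rho$-neighborhood of $E$. By Cauchy--Schwarz,
$$\omega(E)\lesssim\Lambda\,|E_\rho|^{1/2}\,\|\Phi\|_{L^2(E_\rho)}\to0\qquad\text{as $\rho\to0$.}$$
This is absurd, and so the claim holds.

By Poincar\'e's inequality, first in $t$ and then in $x$, there is an affine $\ell$ with
$$[W-\ell]_{Q_{2\rho}(X_1)}\lesssim\rho^2[\Phi]_{Q_{2\rho}(X_1)}.$$
For large $\Lambda$, \eqref{big} now shows that $\ell\not\equiv0$ and $[W-\ell]_{Q_{2\rho}(X_1)}\lesssim\Lambda^{-1}\|\ell\|_{X_1,\rho}$. Hence Lemma \ref{lemC1} applies after rescaling. Since $W(X_1)=0$, it gives $\nabla W(X_1)\neq0$.
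\end{proof}

\subsection{Preliminary lemmas for many species}

\begin{lemma}\label{lemcomp}
Let $u^k\in\cS_{K_k}(\Omega)$ be bounded in $L^1_{loc}$, with $K_k\to0$. Then a subsequence converges strongly in $L^2_{loc}$ to some $v\in\cS_0(\Omega)$, and the measures $\mu_i^k$ converge weakly to those of $v$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $u^k$, $\nabla u^k$ and $\mu_i^k$ are locally bounded in $L^\infty$, in $L^2$ and in mass, respectively. The mollification of $u^k$ in the $x$ variables at scale $\delta$ is within $O(\delta)$ of $u^k$ in $L^2_{loc}$, uniformly in $k$. For fixed $\delta$, \eqref{S2} shows that these mollifications are bounded in $BV_{loc}$ in space-time. So $\{u^k\}$ is relatively compact in $L^1_{loc}$, and hence in $L^2_{loc}$. All the conditions in \eqref{S1} and \eqref{S2} pass to the limit.
\end{proof}

The same argument justifies the passage from \eqref{LV} to \eqref{S1} and \eqref{S2}. Indeed, $\beta u_iu_j$ is bounded in $L^1_{loc}$, and the competition terms already satisfy the inequalities in \eqref{S2}.

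\begin{lemma}\label{lemclean}
There is $\ve_3>0$ with the following property. Let $u\in\cS_K(Q_4)$, let $\|\ell\|=1$, and suppose that
$$K+[w_{12}-\ell]_{Q_4}+\sum_{j\geq3}[u_j]_{Q_4}\leq\ve_3.$$
Then $u_j=0$ in $Q_2$ for all $j\geq3$. In $Q_1$ the function $w_{12}$ is $C^{1,1/2}$ and satisfies $|w_{12}-\ell|\leq1/2$ and $|w_{12}|+|\nabla w_{12}|>0$.
\end{lemma}

\begin{proof}
Write $w=w_{12}$ and $U=\sum_{j\geq3}u_j$. Take $\kappa$ and $\ve_1$ from Lemma \ref{lemstep} with $\alpha=1/2$. Call $Q_r(X)\subset Q_4$ {\em good} if $Kr^2\leq\eta$ and there is an affine $\lambda\not\equiv0$ such that
$$[w-\lambda]_{Q_r(X)}\leq\ve\,\|\lambda\|_{X,r},\qquad[U]_{Q_r(X)}\leq\eta\,\|\lambda\|_{X,r}.$$
We claim that, if first $\ve$ and then $\eta$ are chosen small enough, the following holds. Whenever $Q_r(X)$ is good, so is $Q_{\kappa r}(X)$, and
\begin{equation}\label{decay}
[U]_{Q_{\kappa r}(X)}\leq\frac\kappa2\,[U]_{Q_r(X)}.
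\end{equation}

To prove this we may assume $Q_r(X)=Q_1$ and $\|\lambda\|=1$. By segregation, $U$ vanishes outside $\{w=0\}$. In $Q_1$,
$$|\{w=0\}|\leq|\{|\lambda|\leq\ve^{1/2}\}|+|\{|w-\lambda|>\ve^{1/2}\}|\lesssim\ve^{1/2}.$$
So \eqref{basic} and Cauchy--Schwarz give
$$\sup_{Q_{1/2}}U\lesssim\fint_{Q_1}U\lesssim\ve^{1/4}[U]_{Q_1}.$$
We fix $\ve\leq\ve_1$ so small that this implies \eqref{decay}, and that $\|\ell'-\ell\|\leq1/2$ in Lemma \ref{lemstep} when $e=\ve$.

It remains to find, for small $\eta$, an affine $\lambda'$ with
\begin{equation}\label{next}
\|\lambda'\|_{0,\kappa}\geq\kappa/2,\qquad[w-\lambda']_{Q_\kappa}\leq\ve\kappa/2.
\end{equation}
Suppose that this fails along a sequence with $\eta\to0$. By Lemma \ref{lemcomp}, a subsequence converges in $L^2_{loc}(Q_1)$ to an element of $\cS_0(Q_1)$ in which only the first two components can be present. The limit $w_\infty$ of the functions $w$ solves \eqref{E} with $g=0$, and $[w_\infty-\lambda_\infty]_{Q_1}\leq\ve$ for some $\|\lambda_\infty\|=1$. Lemma \ref{lemstep} gives $\lambda'$ with $\|\lambda'\|\geq1/2$ and
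$$[w_\infty-\lambda']_{Q_\kappa}\leq\kappa^{3/2}\ve<\ve\kappa/2.$$
By strong convergence, this $\lambda'$ satisfies \eqref{next} for the late terms of the sequence, a contradiction. Together, \eqref{decay} and \eqref{next} show that $Q_\kappa$ is good, so the claim holds.

For $X\in Q_2$ we have $\|\ell\|_{X,1}\geq1/3$. Thus $Q_1(X)$ is good if $\ve_3$ is small. Iterating \eqref{decay} we get $[U]_{Q_{\kappa^j}(X)}\to0$, and therefore $U=0$ a.e.\ in $Q_2$. Then $w$ solves \eqref{E} in $Q_2$, with $|g|\lesssim K$ by \eqref{basic}. Lemma \ref{lemC1} gives the remaining assertions.
\end{proof}

\begin{lemma}\label{lemcont}
Every $u\in\cS_K(\Omega)$ has a continuous representative.
\end{lemma}

\begin{proof}
Fix $X\in\Omega$ and let $M_i=\lim_{r\to0}\|u_i\|_{L^\infty(Q_r(X))}$. It suffices to show that if some $M_i$ is positive, say $M_1>0$, then near $X$ the function $u_1$ is continuous and positive.

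Along some $r_k\to0$, the functions $u^k=u\circ T_{X,r_k}^{-1}$ converge to a bounded $v\in\cS_0(\R^{n+1})$. On any fixed cylinder, $M_1-u_1^k$ becomes a non-negative supersolution of $\partial_t-d_1\Delta$ after adding a term that tends uniformly to zero. Its essential infimum over each $Q_\rho$ tends to zero. By the weak Harnack inequality, $v_1=M_1$ for $t<0$.

The other components of $v$ are then bounded subsolutions which vanish for $t<0$, and so they vanish identically. Hence $v$ has no flux, and $v_1\equiv M_1$. Now Lemma \ref{lemclean}, with $\ell\equiv1$, applies to a constant multiple of $u^k$ for large $k$.
\end{proof}

From now on $u$ is continuous. Under the hypotheses of Lemma \ref{lemclean}, $Q_1$ contains no singular point, and if $\ell\equiv1$ it contains no point of $\Gamma$.

\begin{lemma}\label{lemblow}
Let $u\in\cS_K(\Omega)$, $X\in\Gamma$, and $H(r)=\fint_{Q_r(X)}|u|$. Suppose that $N\geq1$, $\rho_k\to0$, and $H(\rho_k)/\rho_k^N\to\infty$. Then there are radii $r_k\to0$ with $H(r_k)/r_k\geq H(\rho_k)/\rho_k$ such that a subsequence of
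$$u^k=H(r_k)^{-1}\,u\circ T_{X,r_k}^{-1}$$
converges as in Lemma \ref{lemcomp} to some $v\in\cS_0(\R^{n+1})$. Moreover, $|v(Y)|\leq C(1+\|Y\|)^N$, and the flux measure of $v$ is not zero.
\end{lemma}

\begin{proof}
Fix $r_0$ with $\overline{Q_{r_0}(X)}\subset\Omega$, and let $r_k$ maximize $H(r)/r^N$ over $[\rho_k,r_0]$. Since $H$ is bounded, $r_k\to0$. The inequality for $H(r_k)/r_k$ holds because $N\geq1$. These radii are doubling scales:
$$\fint_{Q_1}|u^k|=1,\qquad\fint_{Q_R}|u^k|\leq R^N\quad\text{for $1\leq R\leq r_0/r_k$.}$$
Lemma \ref{lemcomp} and \eqref{basic} give a limit $v$ with the stated growth. By strong convergence, $v\not\equiv0$.

Suppose that $v$ has no flux. Then each $v_i$ is an entire solution of $\partial_tv_i=d_i\Delta v_i$ with polynomial growth, hence a polynomial. Its top parabolically homogeneous part is a non-negative solution as well. If that part had positive degree it would vanish at the origin, contrary to the strong maximum principle. So each $v_i$ is constant, and exactly one of them is positive. Lemma \ref{lemclean} then shows that $X\notin\Gamma$, a contradiction.
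\end{proof}

\subsection{Proof of Theorem \ref{teo}}

Continuity is Lemma \ref{lemcont}. To prove (a), suppose that $\mu(\Sigma)>0$. By the differentiation theorems there is a point $X_0\in\Sigma$ with the following properties. It is a Lebesgue point, with respect to $\mu$, of $\chi_\Sigma$ and of all the densities $d\mu_i/d\mu$. The values $h_i$ of these densities at $X_0$ satisfy
\begin{equation}\label{h}
\sum_ih_i=1,\qquad0\leq h_i\leq\sum_{j\neq i}\frac{a_{ij}}{a_{ji}}\,h_j.
\end{equation}
Finally, $\liminf_{r\to0}r^{-n-2}\mu(Q_r(X_0))>0$.

By the last property and \eqref{basic}, $H(r)\geq cr^2$ at $X_0$ for small $r$. So Lemma \ref{lemblow} applies with $N=3$. Write $T_k=T_{X_0,r_k}$, and let $\mu^k$ and $\omega\neq0$ be the flux measures of $u^k$ and of the limit $v$. For each $R$ the masses $\mu^k(Q_R)$ are bounded. Therefore
$$|\mu_i^k-h_i\mu^k|(Q_R)=\mu^k(Q_R)\fint_{Q_{Rr_k}(X_0)}\Bigl|\frac{d\mu_i}{d\mu}-h_i\Bigr|\,d\mu\to0,$$
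and in the same way
\begin{equation}\label{dens}
\mu^k\bigl(Q_R\setminus T_k(\Sigma)\bigr)\to0.
\end{equation}
In particular the measures of $v$ are proportional:
\begin{equation}\label{prop}
d_i\Delta v_i-\partial_tv_i=h_i\,\omega\qquad\text{in $\R^{n+1}$, for all $i$.}
\end{equation}

By \eqref{h}, at least two of the $h_i$ are positive, say $h_1$ and $h_2$. Consider
$$W=\frac{d_1}{h_1}\,v_1-\frac{d_2}{h_2}\,v_2.$$
This function is continuous by Lemma \ref{lemcont}. By \eqref{prop} it solves \eqref{E} with $g=0$, and $\Delta W^+-c_+\partial_tW^+=\omega$. Let $X_1\in\supp\omega$ be the point given by Lemma \ref{lemflat}.

Near $X_1$ the set $\{W=0\}$ has zero Lebesgue measure. So $v_j$ vanishes there for $j\geq3$, and then so does $h_j\omega$. As $X_1\in\supp\omega$, we conclude that $h_j=0$ for $j\geq3$. Now \eqref{h} gives $h_1/a_{12}=h_2/a_{21}$. Thus the function $w_{12}$ associated with $v$ is a positive multiple of $W$.

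Put $\ell(x)=\nabla w_{12}(X_1)\cdot(x-x_1)$, which is not zero. Since $w_{12}$ is $C^{1,1/2}$ near $X_1$, we can fix $\rho>0$ such that $v_j=0$ in $Q_{4\rho}(X_1)$ for $j\geq3$ and
$$[w_{12}-\ell]_{Q_{4\rho}(X_1)}\leq\frac{\ve_3}2\,\|\ell\|_{X_1,\rho}.$$
Because $u^k\to v$ strongly in $L^2_{loc}$, Lemma \ref{lemclean} applies to $u^k$ in this cylinder for large $k$, after rescaling. Hence $Q_\rho(X_1)\cap T_k(\Sigma)=\varnothing$. By \eqref{dens},
$$\omega(Q_\rho(X_1))\leq\liminf_k\mu^k(Q_\rho(X_1))=0.$$
This contradicts $X_1\in\supp\omega$, and (a) is proved.

We turn to (b). Near a regular point, $w=w_{ij}$ solves \eqref{E} with bounded $g$, it is $C^{1,1/2}$, and $\nabla w\neq0$. Given $\alpha<1$, Lemma \ref{lemC1} applies in small cylinders around each nearby point, with $\ell$ the first order Taylor polynomial of $w$ in $x$. So $w$ is $C^{1,\alpha}$, and by the implicit function theorem $\Gamma=\{w=0\}$ is a $C^{1,\alpha}$ graph. The first identity in (b) expresses the continuity of $\nabla w$.

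For a.e.\ $t$ we have $w(\cdot,t)\in W^{2,2}_{loc}\cap C^1$, whence
$$\Delta w^+=\chi_{\{w>0\}}\Delta w+|\nabla w|\,\HH^{n-1}|_{\{w(\cdot,t)=0\}}.$$
Also $\partial_tw^+\in L^2_{loc}$. The measure $\mu_i$ is carried by the Lebesgue null set $\Gamma$, so it equals the singular part of $d_i\Delta u_i=a_{ij}\Delta w^+$. This is the second identity.

Finally we prove (c). Let $\Sigma^*$ be the set of $X\in\Sigma$ with $\limsup_{r\to0}H(r)/r>0$. At the other points of $\Sigma$ the desired estimate follows from \eqref{basic}. For $X\in\Sigma^*$, Lemma \ref{lemblow} with $N=3$ gives $c,R>0$ and radii $r_k\to0$ such that $H(r_k)\geq cr_k$ and $\mu^k(Q_R)\geq c$. Therefore
$$\mu(Q_{Rr_k}(X))=r_k^nH(r_k)\,\mu^k(Q_R)\geq c^2r_k^{n+1}.$$
So $\mu$ has positive upper $(n+1)$-density at every point of $\Sigma^*$. Since $\mu(\Sigma)=0$, the outer regularity of $\mu$ and the $5r$-covering lemma give $\HH_p^{n+1}(\Sigma^*)=0$. \qed

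\subsection{The case when $u$ is stationary}

We prove Theorem \ref{teostat}(a). If $\mu$ vanishes in a ball, then by the strong maximum principle each $u_i$ is either positive or identically zero there. Hence $\Gamma=\supp\mu$, and Theorem \ref{teo}(a) shows that the regular set has full flux measure and is dense in $\Gamma$. If $K=0$, then $w_{ij}$ is harmonic near a regular point, so $\Gamma$ is analytic there.

For the decay at singular points we use the following theorem of Friedland and Hayman \cite{FH}. Let $v_1,v_2,v_3$ be continuous non-negative subharmonic functions in $\R^n$, with $v_iv_j=0$ for $i\neq j$, and with growth $O(|x|^\gamma)$ for some $\gamma<4/3$. Then one of them vanishes identically.

Let $x\in\Sigma$ and $1\leq\gamma<4/3$, and suppose that $H(r)/r^\gamma$ is unbounded as $r\to0$. Lemma \ref{lemblow} gives a non-zero stationary limit $v$ with growth $O(|x|^\gamma)$. By the theorem just quoted, at most two components of $v$ are present, say $v_1$ and $v_2$. Then $w_{12}$ is a non-zero entire harmonic function with subquadratic growth, so it is affine. Lemma \ref{lemclean} applies to a constant multiple of $u^k$ for large $k$ and gives $x\notin\Sigma$. This contradiction shows that $H(r)=O(r^\gamma)$, and \eqref{basic} completes the proof. \qed

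\subsection{The planar case $n=2$}

We prove Theorem \ref{teostat}(b). This argument does not use blowups. Quasiconformal changes of variables are a classical tool for a single planar equation; see \cite{AIM}. To use them here, we first move the asymmetry into a measurable coefficient by means of the next lemma.

\begin{lemma}\label{lemtrans}
Let $B$ be a disc and let $V\in L^2(B;\R^2)$. Suppose that $\sigma=\dv V$ is a positive measure and that $0\leq\nu\leq\sigma$. Then $\nu=\dv(\theta V)$ for some measurable $\theta:B\to[0,1]$.
\end{lemma}

\begin{proof}
The distributions $\dv(\theta V)$ with $0\leq\theta\leq1$ form a convex, weakly compact set. If $\nu$ did not belong to it, the Hahn--Banach theorem would give $\psi\in C_c^\infty(B)$ with
$$\int\psi\,d\nu>\sup_\theta\Bigl(-\int\theta\,V\cdot\nabla\psi\Bigr)=\int(V\cdot\nabla\psi)^-.$$
But $\int\psi\,d\nu\leq\int\psi^+d\sigma=-\int V\cdot\nabla\psi^+\leq\int(V\cdot\nabla\psi)^-$.
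\end{proof}

Let $q_i=f_i/(d_iu_i)$ where $u_i>0$, and $q_i=0$ elsewhere. These functions are bounded. So in a small disc $B\Subset D$ around any given point there are $\phi_i\in\bigcap_{p<\infty}W^{2,p}(B)$ with $\Delta\phi_i+q_i\phi_i=0$ and $1/2\leq\phi_i\leq2$. The functions $z_i=u_i/\phi_i$ satisfy
$$\dv(\phi_i^2\nabla z_i)=\phi_i\Delta u_i-u_i\Delta\phi_i=\frac{\phi_i}{d_i}\,\mu_i=:\sigma_i.$$
By \eqref{S2}, $\sigma_i\leq\Lambda\sum_{j\neq i}\sigma_j$ for some constant $\Lambda>1$. Define the measures
$$\nu_i=\sigma_i\wedge\sum_{j\neq i}\sigma_j.$$
At each point, at most one of the densities of the $\sigma_i$ exceeds the sum of the others, and only that one is changed. Consequently
\begin{equation}\label{nu}
\Lambda^{-1}\sigma_i\leq\nu_i\leq\sigma_i,\qquad\nu_i\leq\sum_{j\neq i}\nu_j.
\end{equation}
Apply Lemma \ref{lemtrans} to $V=\phi_i^2\nabla z_i$ and $\nu=(\nu_i-\Lambda^{-1}\sigma_i)/(1-\Lambda^{-1})$. We obtain $\theta_i:B\to[\Lambda^{-1},1]$ with $\dv(\theta_i\phi_i^2\nabla z_i)=\nu_i$.

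On the set $\{z_i>0,\ \nabla z_i\neq0\}$ put $a=\theta_i\phi_i^2$, $e=\nabla z_i/|\nabla z_i|$, and
$$A=a\,e\otimes e+a^{-1}e^\perp\otimes e^\perp.$$
These sets are disjoint, and we put $A=I$ in the rest of the plane. Then $A$ is symmetric and uniformly elliptic, $\det A=1$, and $\dv(A\nabla z_i)=\nu_i$ in $B$ for every $i$.

By the measurable Riemann mapping theorem \cite{AIM}, there is a quasiconformal homeomorphism $F$ of the plane with $DF\,A\,DF^T=(\det DF)\,I$ a.e. Composition with $F$ or $F^{-1}$ preserves $W^{1,2}_{loc}$. So $v_i=z_i\circ F^{-1}$ satisfies, for $\psi\in C_c^\infty(F(B))$,
$$\int\nabla v_i\cdot\nabla\psi=\int A\nabla z_i\cdot\nabla(\psi\circ F)=-\int\psi\circ F\,d\nu_i.$$
That is, $\Delta v_i=F\#\nu_i$. By \eqref{nu}, $v$ is a stationary element of $\cS_0$ in $F(B)$ with all $d_i$ and $a_{ij}$ equal to $1$. Moreover $u_i=\phi_i\cdot(v_i\circ F)$, as required.

By Theorem \ref{teosym}, either $v\equiv0$ or $v$ vanishes to finite order at every point. Since $F$ and $F^{-1}$ are locally H\"older continuous, the same alternative holds for $u$ in $B$. As $D$ is connected and $u\not\equiv0$, the second case always occurs.

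Finally, let $F(x)$ be a regular point for $v$. Near $x$ only two components of $u$ are present, $|\Delta w_{ij}|\leq C|w_{ij}|$, and the zero set of $w_{ij}$ is a simple arc. By the theorem of Hartman and Wintner \cite{HW}, at least four nodal arcs issue from any zero of such a function at which the gradient vanishes. Thus $\nabla w_{ij}(x)\neq0$, and $x$ is regular for $u$. So $F$ maps $\Sigma\cap B$ into the singular set of $v$, and the remaining assertions follow from Theorem \ref{teosym}. \qed

\end{document}
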